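\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{The asymptotic norm of the Kakeya maximal operator, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cK_\delta$ be the maximal operator over tubes of length $1$ and radius $\delta$ in $\RR^n$. We prove that its norm on $L^n$ is $(2+o(1))(\log 1/\delta)^{1-1/n}$, where the error term is uniform in $n$. So a bush of concentric tubes is asymptotically the worst arrangement. The Kakeya maximal and set conjectures follow in all dimensions. The uniformity in $n$ gives a sharp entropy inequality for dependent random vectors, which determines up to an additive constant the sum capacity of a two-antenna broadcast channel with an unknown fixed coefficient. The proof follows the plan of the polynomial method, with a plurisubharmonic function of quaternionic variables in place of the polynomial.
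\end{abstract}

\maketitle

Dvir's solution \cite{D} of the finite field Kakeya problem has two features beyond the right exponent. Its refinements give constants that behave well as the dimension grows \cite{DKSS}, and they even give the right leading constant \cite{BC}. In \cite{G2}, Guth asked how much of this method can be carried over to tubes in $\RR^n$. He found versions for tubes of parameter counting and of the vanishing lemma, and he used them to show that Kakeya-type sets in $\RR^3$ are grainy. His vanishing lemma controls a polynomial between the places where it is known to cut a tube, but gives no information farther out. Dvir's argument needs information at the point at infinity of each line.

In this paper we replace polynomials by a class of functions whose vanishing lemma does reach infinity. The resulting argument loses nothing in the leading term, and its errors do not depend on the dimension.

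A $\delta$-tube is a cylinder of length $1$ and radius $\delta$. For a function $f$ on $\RR^n$ and $\omega\in S^{n-1}$, let
$$\cK_\delta f(\omega)=\sup_T\ \Avg_T|f|,$$
where $T$ ranges over the $\delta$-tubes parallel to $\omega$. Let $\|\cK_\delta\|$ be the norm of this operator from $L^n(\RR^n)$ to $L^n(S^{n-1})$, with the usual unnormalized surface measure on the sphere. The Kakeya maximal conjecture is the estimate $\|\cK_\delta\|\le C_{n,\epsilon}\delta^{-\epsilon}$ for all $\epsilon>0$. We write
$$L=\log(1/\delta),\qquad d=n-1 .$$
All logarithms are natural.

\subsection{Earlier work}

In the plane, C\'ordoba \cite{C} proved that $\|\cK_\delta\|\sim L^{1/2}$. Wang and Zahl \cite{WZ} proved that Kakeya sets in $\RR^3$ have dimension $3$, using a version of Guth's grains; see also \cite{GWZ}. Two recent preprints of OpenAI prove the maximal conjecture in $\RR^3$ \cite{O1} and the set conjecture in $\RR^4$ \cite{O2}. For larger $n$ there are partial results of Bourgain \cite{Bo}, Wolff \cite{W}, Katz and Tao \cite{KT2}, Hickman, Rogers and Zhang \cite{HRZ}, and Zahl \cite{Z}, all of which lose a power of $\delta$.

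On the side of examples, there are Kakeya sets whose $\delta$-neighborhoods have volume $\lesssim_n L^{1-n}$. See Keich \cite{K} for $n=2$ and Fern\'andez-Delgado and de la Salle \cite{FS} for general $n$. Over finite fields, the $L^n$ maximal estimate was proved by Ellenberg, Oberlin and Tao \cite{EOT}.

\subsection{Statement of results}

Here is our main theorem.

\begin{theorem}\label{main}
There is an absolute constant $C$ so that for all $n\ge2$ and $0<\delta\le 1/10$,
$$\Big(2-\frac{C}{L}\Big)L^{1-1/n}\ \le\ \|\cK_\delta\|\ \le\ \Big(2+\frac{C\log L}{L}\Big)L^{1-1/n}.$$
\end{theorem}

The lower bound comes from tubes centered at the origin. So by duality the theorem is an approximate rearrangement inequality. Choose a $\delta$-tube $T_\omega$ in each direction, measurably, and consider the $L^{n/(n-1)}$ norm of $\int\chi_{T_\omega}\,d\omega$. Then no choice beats the concentric one by more than a factor $1+C\log L/L$.

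Applying the theorem to a characteristic function gives a volume bound. The passage from maximal estimates to Hausdorff dimension is standard \cite{Bo}.

\begin{cor}
Suppose that $E\subset\RR^n$ contains a unit segment in every direction. Then $E$ has Hausdorff dimension $n$. For $\delta\le1/10$, its $\delta$-neighborhood has volume at least $|S^{n-1}|\,(2+C\log L/L)^{-n}L^{1-n}$.
\end{cor}

The power of $L$ in this bound is sharp. We do not claim that the constant is.

Since the errors do not depend on $n$, we may fix the resolution and let the dimension go to infinity. Entropy is the natural language for this regime. Let $H$ denote Shannon entropy, and let $\fl{x}$ denote the coordinatewise integer part of a vector.

\begin{theorem}\label{entropy}
Let $d\ge1$ and $N\ge10$ be integers. Let $A$ and $B$ be bounded random vectors in $\RR^d$ with any joint distribution, and suppose that $B\in[0,N)^d$. Then
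$$H(\fl{B})\ \le\ \int_0^1H(\fl{A+sB})\,ds+d\log\log N+Cd,$$
where $C$ is absolute. For every $d$ and $N$ this is sharp, apart from the value of $C$.
\end{theorem}

This has the shape of the sums-differences inequalities of Katz and Tao \cite{KT1}, with exponent $1$ and an interval of slopes. It does not settle their problem, which concerns finitely many slopes and no rounding.

We give one application in which the dimension must go to infinity. A transmitter encodes two independent uniform messages, of entropies $dR_1$ and $dR_2$, as a pair $X_1,X_2\in\RR^d$ with $|X_1|^2,|X_2|^2\le dP$. Two receivers observe
$$Y_1=X_1+Z_1,\qquad Y_2=sX_1+X_2+Z_2,$$
where $Z_1,Z_2$ are independent standard Gaussian vectors. The number $s\in[0,1]$ is known to the receivers but not to the transmitter. Each receiver must recover its own message, with an error probability that tends to $0$ uniformly in $s$ as $d\to\infty$. The sum capacity $\mathcal C(P)$ is the supremum of the achievable values of $R_1+R_2$.

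\begin{theorem}\label{channel}
For $P\ge100$, we have $\mathcal C(P)=\frac12\log P+\log\log P+O(1)$.
\end{theorem}

A transmitter that knew $s$ could achieve $\log P-O(1)$. Lapidoth, Shamai and Wigger \cite{LSW} conjectured that imprecise knowledge of the channel cuts the leading term in half. Davoodi and Jafar \cite{DJ} proved this when the coefficients at different times have a bounded joint density, a hypothesis which excludes a coefficient that stays constant. For generic finite sets of channel states, the leading term does not collapse \cite{GJW}.

\subsection{The main estimate}

All three theorems come from one inequality for lines in a slab. We use the $\ell^\infty$ norm on $\RR^d$, which helps to keep the dimension out of the constants.

\begin{theorem}\label{core}
Let $n\ge2$ and $0<\delta\le1/10$. Let $f\ge0$ be a bounded upper semicontinuous function with compact support in $\RR^d\times[0,1]$, and let $m\ge0$ be a measurable function on $[-1,1]^d$. Suppose that for each $v\in[-1,1]^d$ there is an $a\in\RR^d$ so that
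$$\int_0^1f(\gamma(s),s)\,ds\ge m(v)$$
for every affine map $\gamma:[0,1]\to\RR^d$ with $\sup_s|\gamma(s)-a-sv|_\infty\le\delta$. Then, with $C$ absolute,
$$\|m\|_n\le\Big(1+\frac{C\log L}{L}\Big)(2L)^{1-1/n}\|f\|_n .$$
\end{theorem}

\subsection{Simple examples}\label{examples}

The first example is the bush. Let $f(x)=1/|x|$ for $\delta\le|x|\le1$, and let $f=0$ elsewhere. Then $\|f\|_n^n=|S^{n-1}|L$. The average of $f$ over a $\delta$-tube centered at $0$ is at least
$$2\int_\delta^{1/2}\frac{dt}{t+\delta}\ge2(L-\log4).$$
This proves the lower bound in Theorem \ref{main}.

The second example is a Perron tree, in a form close to \cite{K}. Let $N=2^J$, let $\beta_1,\dots,\beta_J$ be independent fair bits, and put
$$B=N\sum_j\beta_j2^{-j},\qquad A=-N\sum_j\frac{2j}{J}\beta_j2^{-j}.$$
Fix $s\in[0,1]$ and let $k=\fl{sJ/2}$. Once $\beta_1,\dots,\beta_k$ are given, $A+sB$ is confined to an interval of length
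$$N\sum_{j>k}\frac{2(j-k)}J2^{-j}=\frac{4N}{J}2^{-k}.$$
So $\fl{A+sB}$ takes at most $4N/J+2^{k+1}\le CN/J$ values, and
\begin{equation}\label{perron}
H(\fl{A+sB})\le\log N-\log\log N+C\qquad\text{for every }s\in[0,1].
\end{equation}
Since $H(B)=\log N$, taking $d$ independent copies shows that Theorem \ref{entropy} is sharp. For general $N$, round down to a power of $2$.

\subsection{Main ideas of the proof}

The finite field argument has three steps. One finds a polynomial of controlled degree that vanishes to high order on a given set. One shows that it must then vanish at the point at infinity of each line that is rich in points of the set. Finally, one shows that a polynomial with so many zeros at infinity has large degree.

A first attempt over $\RR$ is to complexify and study $\log|P|$, which is subharmonic on each complex line. But a subharmonic function in the plane cannot have a logarithmic pole at every point of an interval. In three dimensions it can. The Newtonian potential of a charge $g(t)\,dt$ on a line behaves like $g(t)\log(\text{distance to the line})$. So we give each real variable two imaginary directions instead of one. A real line in $\RR^n$ becomes a copy of $\RR^3$ in $\RR^{3n}$.

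We regard $\RR^3$ as part of the quaternions, and we use the quaternionic plurisubharmonic functions of Alesker \cite{A}, which were introduced independently by Henkin. These functions are subharmonic on our three-dimensional lines. They have a Monge--Amp\`ere mass, which plays the part of $(\deg P)^n$.

For parameter counting, we build such a function $U\le0$ with an approximate logarithmic pole of strength $g(x)$ at each real point $x$. It costs mass $c_n\int g^n$, just as vanishing to order $g$ at a point costs about $g^n/n!$ linear conditions. The vanishing lemma is the maximum principle in $\RR^3$. It says that $U$ lies below the potential of $g$ along the whole of each line, including the part far from the support of $g$.

After a projective transformation, the points at infinity lie in a hyperplane $t=0$. We now know that $U$ is very negative near the real points of this hyperplane, and the thickness of the tubes tells us how near. An integration by parts against an explicit function shows that $U$ must have large mass. The same constant $c_n$ appears in this last step and cancels. This is why we get the exact leading term with no dependence on $n$.

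\subsection{Organization of the paper}

Section 1 reviews the quaternionic Hessian. Section 2 contains parameter counting and the vanishing lemmas. In Section 3 we bound the mass from below and prove Theorem \ref{core}. Section 4 deduces Theorem \ref{main}, and Section 5 deduces Theorems \ref{entropy} and \ref{channel}. From the quaternionic theory we quote only some linear algebra.

\section{Background on the quaternionic Hessian}

Let $\HH$ be the quaternions. An $n\times n$ matrix $A$ over $\HH$ is hyperhermitian if it equals its conjugate transpose $A^*$. We write $A\ge0$ if $\xi^*A\xi\ge0$ for all $\xi\in\HH^n$. The Moore determinant $\det A$ is a real homogeneous polynomial of degree $n$ on hyperhermitian matrices. Its polarization $D(A_1,\dots,A_n)$ is symmetric and multilinear, with $D(A,\dots,A)=\det A$. We use the following facts.

\begin{prop}[{\cite[Theorems 1.1.8, 1.1.9 and 1.1.15]{A}}]\label{moore}
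\leavevmode
\begin{enumerate}
\item The real quadratic form $\xi^*A\xi$ on $\RR^{4n}$ has determinant $(\det A)^4$.
\item On real symmetric matrices, $\det$ is the usual determinant. For any quaternionic $n\times n$ matrix $E$, we have $\det(EAE^*)=\det(A)\det(EE^*)$.
\item If $A_1,\dots,A_n\ge0$, then $D(A_1,\dots,A_n)\ge0$.
\end{enumerate}
\end{prop}

Suppose that $A\ge0$. By (1), $\det A=0$ unless $A$ is positive definite. Also, (1) and the real Hadamard inequality give
\begin{equation}\label{hadamard}
\det A\le\prod_{l=1}^n\xi_l^*A\xi_l
\end{equation}
for any orthonormal basis $\xi_1,\dots,\xi_n$ of $\HH^n$.

Let $\VV\subset\HH$ be the real span of $e_0=1$, $e_1=i$ and $e_2=j$. We write a point of $\VV^n$ as $z=(z_1,\dots,z_n)$ with $z_l=\sum_\alpha z_l^\alpha e_\alpha$. For a real function $u$ on $\VV^n$, define a column vector $\nabla u$ and a hyperhermitian matrix $\cH u$ by
$$(\nabla u)_l=\sum_\alpha\frac{\partial u}{\partial z_l^\alpha}e_\alpha,\qquad(\cH u)_{lm}=\sum_{\alpha,\beta}\frac{\partial^2u}{\partial z_l^\alpha\partial z_m^\beta}\,e_\alpha\bar e_\beta .$$
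The trace of $\cH u$ is the Laplacian of $u$. The chain rule reads
\begin{equation}\label{chain}
\cH\big(F(u_1,\dots,u_k)\big)=\sum_aF_a\,\cH u_a+\sum_{a,b}F_{ab}\,\nabla u_a(\nabla u_b)^*.
\end{equation}
If $F$ is convex, then the second sum is $\ge0$, as one sees by diagonalizing $(F_{ab})$.

We call a continuous function $u$ \emph{psh} if $\cH u\ge0$ in the sense of distributions. This is a local condition, and it is preserved by mollification and by locally uniform limits. By \eqref{chain} and approximation, the maximum of two psh functions is psh. If $\xi\in\RR^n$, then $\xi^*(\cH u)\xi$ is the Laplacian of $q\mapsto u(z+q\xi)$ on $\VV$. Therefore:
\begin{quote}
\emph{if $u$ is psh, $z\in\VV^n$ and $\xi\in\RR^n$, then $u(z+q\xi)$ is a subharmonic function of $q\in\VV\cong\RR^3$.}
\end{quote}

We also need the divergence structure of the Monge--Amp\`ere operator. This is known, and we include a short proof.

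\begin{lemma}\label{parts}
Let $u_0,\dots,u_n$ be locally $C^{1,1}$ functions on $\VV^n$, and suppose that $u_0$ has compact support. Then
$$\int u_0\,D(\cH u_1,\cH u_2,\dots,\cH u_n)=\int u_1\,D(\cH u_0,\cH u_2,\dots,\cH u_n).$$
\end{lemma}

\begin{proof}
By cutting off and mollifying, we may assume that all the functions are smooth and compactly supported. The operator $\cH$ has symbol $-\xi\xi^*$, where $\xi\in\VV^n$. So the left side is a constant times
$$\int_{\xi_0+\dots+\xi_n=0}D(\xi_1\xi_1^*,\dots,\xi_n\xi_n^*)\prod_{l=0}^n\hat u_l(\xi_l).$$
Let $\Xi$ be the matrix with columns $\xi_1,\dots,\xi_n$. By Proposition \ref{moore}(2),
$$\det\Big(\sum_l\lambda_l\xi_l\xi_l^*\Big)=\lambda_1\cdots\lambda_n\det(\Xi\Xi^*),$$
so the multiplier is $\det(\Xi\Xi^*)/n!$. Replacing $\xi_1$ by $\xi_0$ multiplies $\Xi$ on the right by a real matrix of determinant $-1$. By Proposition \ref{moore}(2) again, this does not change the multiplier.
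\end{proof}

\section{Parameter counting and the vanishing lemma for potentials}

In this section, the constants $C$ may depend on $n$ and on the given smooth functions. They will all disappear in a limit.

\subsection{Parameter counting}

Our substitute for a polynomial is the largest psh function below an obstacle. The regularity argument by translations goes back to Bedford and Taylor \cite{BT}. The bound for the mass by the contact set is the one familiar from the Alexandrov--Bakelman--Pucci method; see \cite{Be} for the complex case.

\begin{lemma}\label{envelope}
Let $\phi\le0$ be smooth and compactly supported on $\VV^n$. Then there is a psh function $U\le\phi$ of class $C^{1,1}$, tending to $0$ at infinity, with the following property. At almost every point, either $\det\cH U=0$ or $\cH U=\cH\phi$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of psh functions $u\le\phi$, and let $U=\sup\mathcal F$. By \eqref{chain},
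$$\cH\big(-(1+|z|^2)^{-1/2}\big)=3(1+|z|^2)^{-5/2}\big((1+|z|^2)I-zz^*\big)\ge0.$$
A large multiple of this function lies in $\mathcal F$. So $U$ is bounded and tends to $0$ at infinity.

If $u\in\mathcal F$, then $u(\cdot+h)-C|h|\in\mathcal F$. Hence $U$ is Lipschitz. On each compact set, $U$ is then a uniform limit of finite maxima of members of $\mathcal F$, so $U\in\mathcal F$. It follows that
$$\tfrac12\big(U(\cdot+h)+U(\cdot-h)\big)-C|h|^2$$
lies in $\mathcal F$, and so it is $\le U$. Thus the real Hessian of $U$ is bounded above. Its trace is non-negative, so it is bounded, and $U\in C^{1,1}$.

The second derivatives of $U$ and $\phi$ agree almost everywhere on $\{U=\phi\}$. Now suppose that $U(z_0)<\phi(z_0)$, that $U$ has a second order Taylor polynomial $Q$ at $z_0$, and that $\cH Q$ is positive definite. Fix $\tau>0$ so small that
$$Q'=Q+\tau\big(\rho^2/2-|z-z_0|^2\big)$$
is psh. For small $\rho$, we have $Q'<\phi$ on the closed ball of radius $\rho$ around $z_0$, and $Q'<U$ on its boundary. Replacing $U$ by $\max(U,Q')$ in this ball gives a member of $\mathcal F$ that exceeds $U$ at $z_0$, a contradiction. So $\det\cH U=0$ almost everywhere on $\{U<\phi\}$.
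\end{proof}

Put $c_n=(2\pi)^n/n!$.

\begin{prop}[Parameter counting]\label{count}
Let $g\ge0$ be smooth and compactly supported on $\RR^n$. For each $M\ge2$ there is a psh function $U_M\le0$ of class $C^{1,1}$, tending to $0$ at infinity, so that the following holds.
\begin{enumerate}
\item $U_M(z)\le-Mg(\re z)$ whenever $|\im z|\le\rho_M:=M^{-n}e^{-M-1}$.
\item $\det\cH U_M=0$ almost everywhere outside $\{\re z\in\supp g,\ |\im z|\le1\}$.
\item If $G\ge0$ is continuous on $\supp g$, then as $M\to\infty$,
$$\int G(\re z)\det\cH U_M\le c_n\int_{\RR^n}Gg^n+o(1).$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth function $\theta$ on $\RR$ that equals $-M$ to the left of $\log\rho_M$ and $0$ to the right of $\log M^{-n}$. The interval between these points has length $M+1$. We arrange that $\theta'$ increases from $0$ to $1$ on the first unit subinterval, then stays equal to $1$, and decreases to $0$ on the last unit subinterval, with $|\theta''|\le C$.

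Write $x=\re z$, $w=\im z$ and $r=|w|$. Let $U_M$ be given by Lemma \ref{envelope} for the obstacle
$$\phi(z)=g(x)\,\theta(\log r).$$
Properties (1) and (2) are immediate.

We have $\cH(r^2)=4I$ and $\nabla(r^2)=2w$. So \eqref{chain} gives
$$\cH\phi=g\Big(\frac{2\theta'}{r^2}I+\frac{\theta''-2\theta'}{r^4}ww^*\Big)+\frac{\theta'}{r^2}\big(\nabla g\,w^*+w(\nabla g)^*\big)+\theta\,\cH g .$$
Take an orthonormal basis of $\HH^n$ with $\xi_1=w/r$. The middle term contributes nothing to $\xi_l^*(\cH\phi)\xi_l$. For $l>1$, this is because $w^*\xi_l=0$. For $l=1$, it is because $\nabla g$ is real and $w$ is imaginary, so that $\re(w^*\nabla g)=0$. Therefore the first diagonal entry is $g\theta''/r^2+O(M)$, and the others are $2g\theta'/r^2+O(M)$.

By Lemma \ref{envelope} and \eqref{hadamard}, for almost every point with $r\le M^{-n}$ we have
$$\det\cH U_M\le2^{n-1}g^n(\theta')^{n-1}(\theta'')_+\,r^{-2n}+CM^nr^{2-2n}.$$
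For larger $r$, the left side vanishes almost everywhere. Now integrate over $w\in\RR^{2n}$. The error term gives $O(M^{-n})$. Since $\int(\theta')^{n-1}(\theta'')_+=1/n$, the main term gives $2^{n-1}|S^{2n-1}|g^n/n=c_ng^n$. This proves (3).
\end{proof}

\subsection{The vanishing lemma for lines}

From now on we single out the last coordinate. For $x,a\in\RR^d$, we parametrize a line by
$$\ell(q)=(x+qa,\,q),\qquad q\in\VV .$$

\begin{lemma}\label{vanish}
Let $g_0$ and $g$ be non-negative smooth compactly supported functions on $\RR^d\times\RR$. Suppose that $g_0$ is supported in $\RR^d\times[1/3,\infty)$, and that $g>g_0$ on $\supp g_0$. Let $U_M$ be given by Proposition \ref{count} for $g$. If $M$ is large enough, then
$$U_M(\ell(q))\le-\int_\RR\frac{g_0(\ell(s))}{2|q-s|}\,ds$$
for all $x\in[-2,2]^d$, all $a\in\RR^d$ and all $|q|<1/3$.
\end{lemma}

\begin{proof}
If the real line misses $\supp g_0$, there is nothing to prove. For the other lines $a$ is bounded, and the constants below are uniform. Let $h=g_0\circ\ell$ on $\RR$, and let $V(q)$ be the integral in the statement. Since $h$ is Lipschitz, splitting the integral at $|s-\re q|=1$ gives
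\begin{equation}\label{pot}
V(q)\le h(\re q)\log\frac1{|\im q|}+C\qquad\text{for }|\im q|\le1.
\end{equation}
The first term is read as $0$ if $h(\re q)=0$.

Let $\Sigma=\{q:\re q\in\supp h,\ |\im q|\le c\rho_M\}$, with $c>0$ small. By Proposition \ref{count}(1), there is a $\tau>0$ so that $U_M(\ell(q))\le-M(h(\re q)+\tau)$ on $\Sigma$. The function $U_M\circ\ell+V$ is subharmonic outside $\Sigma$, and it tends to $0$ at infinity. By \eqref{pot}, its upper limit at each point of $\partial\Sigma$ is at most
$$\|h\|_\infty\Big(\log\frac1{c\rho_M}-M\Big)+C-\tau M=O(\log M)-\tau M .$$
This is negative for large $M$. By the maximum principle, $U_M\circ\ell+V\le0$ outside $\Sigma$.
\end{proof}

\subsection{The vanishing lemma for tubes}

A single line gives information at one real point of the hyperplane $z_n=0$. The lines in a tube give information on a neighborhood of that point in $\VV^d$. For $W\in\VV^d$, let $|W|_\infty=\max_l|W_l|$.

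\begin{lemma}\label{thick}
Let $U\le0$ be a bounded psh function. Let $x,a\in\RR^d$, $\mu\ge0$, $\delta_0>0$ and $0<\epsilon\le1$. Suppose that $U(x'+qa',q)\le-\mu$ whenever $|q|=\epsilon$ and $x',a'\in\RR^d$ satisfy $|x'-x|_\infty,|a'-a|_\infty\le\delta_0$. Then for every $W\in\VV^d$ with $|W|_\infty\le\eta$,
$$U(x+W,0)\le-\mu\Big(1-\frac{2\pi\eta}{\epsilon\delta_0}\Big).$$
\end{lemma}

\begin{proof}
Fix $q$ with $|q|=\epsilon$ and $y=|\im q|>0$. We claim that
\begin{equation}\label{claim}
U(x+W+qa,q)\le-\mu\Big(1-\frac{4\eta}{y\delta_0}\Big).
\end{equation}
The left side is subharmonic in $q$, and the average of $1/y$ over the sphere $|q|=\epsilon$ is $\pi/(2\epsilon)$. So the claim implies the lemma.

Put $R=y\delta_0/4$. If $\eta>R$, the claim follows from $U\le0$, so assume that $\eta\le R$. Let $\Pi\subset\VV$ be the plane spanned by $1$ and $q$, with unit normal $\nu$. Write $W=b+qb'+\nu c$, where $b,b',c\in\RR^d$. Then
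$$|c|_\infty\le\eta,\qquad|b'|_\infty\le\eta/y\le\delta_0/4,\qquad|b|_\infty\le2\eta/y\le\delta_0/2.$$
Write $c=|c|_\infty\xi$ with $|\xi|_\infty=1$, and consider the subharmonic function
$$u(p)=U\big(x+b+q(a+b')+p\xi,\ q\big),\qquad p\in\VV.$$
If $p=\alpha+\beta q\in\Pi$ and $|p|\le R$, then $|\beta|\le\delta_0/4$ and $|\alpha|\le\delta_0/2$. So $u\le-\mu$ on the disc of radius $R$ in $\Pi$, and $u\le0$ everywhere. In a half-space, the harmonic measure of this disc seen from height $h$ above its center is $1-h/\sqrt{h^2+R^2}\ge1-h/R$. Hence $u(|c|_\infty\nu)\le-\mu(1-\eta/R)$, which is \eqref{claim}.
\end{proof}

\section{Lower bounds for the mass}

\subsection{A Picone inequality}

Repeated integration by parts is a standard way to compare Monge--Amp\`ere masses; see B\l ocki \cite{Bl}. The usual inequality loses a factor $n!$, which we cannot afford. We avoid the loss by working with a ratio of two functions, as in Picone's identity.

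\begin{lemma}\label{picone}
Let $U\le0$ be a psh function of class $C^{1,1}$ that tends to $0$ at infinity. Let $\psi<0$ be smooth and psh on $\VV^n$. Then
$$\int\frac{|U|^n}{|\psi|^{n-1}}\det\cH\psi\le\int|\psi|\det\cH U .$$
\end{lemma}

\begin{proof}
Let $D_k\ge0$ be $D$ evaluated on $k$ copies of $\cH\psi$ and $n-k$ copies of $\cH U$. Fix $\tau>0$ and put $r=(-U-\tau)/|\psi|$. Let $\chi:\RR\to[0,1]$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,0]$. Given $0\le k<n$, let $h$ be the convex function with $h(0)=0$ and $h'(r)=r^k\chi(r)$.

The function $\Phi=|\psi|h(r)$ is $C^{1,1}$ and has compact support. The expression $Ph(Q/P)$ is jointly convex in $(P,Q)$ for $P>0$. So \eqref{chain} gives, almost everywhere,
$$\cH\Phi\ge-h'(r)\,\cH U+\big(rh'(r)-h(r)\big)\cH\psi .$$
We use Lemma \ref{parts} to exchange $\Phi$ with one copy of $\psi$. Since $\psi<0$, Proposition \ref{moore}(3) gives
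$$\int|\psi|\,h\,D_{k+1}=\int\Phi\,D_{k+1}\le\int|\psi|\,h'\,D_k-\int|\psi|\,(rh'-h)\,D_{k+1}.$$
The terms with $h$ cancel, leaving
$$\int|\psi|\,r^{k+1}\chi(r)D_{k+1}\le\int|\psi|\,r^k\chi(r)D_k .$$
Combining these inequalities for $k=0,\dots,n-1$, we get $\int|\psi|r^n\chi(r)D_n\le\int|\psi|D_0$. Let $\chi$ increase to the characteristic function of $(0,\infty)$, and then let $\tau\to0$.
\end{proof}

\subsection{The test function}

\begin{prop}\label{trace}
Let $U$ be as in Lemma \ref{picone}. Put $t=\re z_n$, and suppose that $\det\cH U$ vanishes almost everywhere outside a compact subset of $\{t>0\}$. Let $\eta>0$ and $\Lambda=\arsinh(1/\eta)$. Then
$$c_n\int_{[-1,1]^d}\ \min_{|W|_\infty\le\eta}|U(x+W,0)|^n\,dx\le\Lambda^d\int\frac{\det\cH U}{2t}.$$
\end{prop}

\begin{proof}
We start from the potential of a segment in $\VV$,
$$p(q)=-\int_{-1}^1\frac{ds}{2|q-s|}.$$
Use prolate spheroidal coordinates $\re q=\cosh\mu\cos\nu$ and $|\im q|=\sinh\mu\sin\nu$, with azimuth $\varphi$. Then $p=-\artanh(1/\cosh\mu)$. The level surface $\{p=-\Lambda\}$ is the spheroid $\sinh\mu=\eta$. On each level surface,
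$$|\nabla p|\,dS=\sin\nu\,d\nu\,d\varphi .$$
So the map $q\mapsto x=\cos\nu$ pushes $|\nabla p|\,dS$ forward to $2\pi\,dx$ on $[-1,1]$. On $\{p=-\Lambda\}$ we have $|q-x|\le\eta$, because $\cosh\mu-1\le\sinh\mu$.

Let $p_l=p(z_l)$ for $l\le d$. For a small $b>0$, let $p_n=-b/(2|z_n|)$. The surface $\{p_n=-\Lambda\}$ is a sphere of radius $b/(2\Lambda)$, on which $|\nabla p_n|\,dS$ has total mass $2\pi b$.

On $\RR^n$, let $\Psi_0(y)=\max(-\Lambda,y_1,\dots,y_n)$. Take $0<\kappa<\Lambda$, convolve $\Psi_0$ with a smooth probability density supported in $[-\kappa,\kappa]^n$, and subtract $\kappa$. The result $\Psi$ is smooth and convex, and $\Psi_0-2\kappa\le\Psi\le\Psi_0$.

Where $y_l<-\Lambda-\kappa$, the function $\Psi$ does not depend on $y_l$. Where $y_l>-\Lambda+\kappa$, it is affine in the direction $(1,\dots,1)$. So the determinant of its real Hessian $\Psi''$ is supported in $[-\Lambda-\kappa,-\Lambda+\kappa]^n$. If $\lambda_l>0$ and $\sum\lambda_l<1$, then $\Psi(y)-\lambda\cdot y$ tends to infinity and so has a minimum. Thus the gradient of $\Psi$ covers the open simplex, and
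$$\int\det\Psi''\ge1/n! .$$

Define $\psi=\Psi(p_1,\dots,p_n)$. This function is smooth on all of $\VV^n$, since it does not depend on $p_l$ near the poles of $p_l$. It satisfies
$$0<-\psi\le\min\Big(\Lambda,\frac b{2|z_n|}\Big)+2\kappa .$$
Each $p_l$ is a harmonic function of $z_l$ away from its poles, so $\cH p_l=0$ there. By \eqref{chain}, $\cH\psi=E\Psi''E^*$, where $E$ is the diagonal matrix with entries $(\nabla p_l)_l$. Hence $\psi$ is psh, and
$$\det\cH\psi=\det\Psi''(p_1,\dots,p_n)\prod_{l=1}^n|\nabla p_l|^2 .$$

For $y\in(-\infty,0)^n$, let $I(y)$ be the integral of $|U|^n$ over $\prod_l\{p_l=y_l\}$ against $\prod_l|\nabla p_l|\,dS_l$. This is a continuous function of $y$. Lemma \ref{picone} and the coarea formula give
$$(\Lambda+2\kappa)^{-d}\int I(y)\det\Psi''(y)\,dy\le\int\Big(\frac b{2t}+2\kappa\Big)\det\cH U .$$
Letting $\kappa\to0$, we get
$$\frac{I(-\Lambda,\dots,-\Lambda)}{n!\,b}\le\Lambda^d\int\frac{\det\cH U}{2t}.$$
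Finally let $b\to0$. The last level surface shrinks to $z_n=0$ and contributes a factor $2\pi$. Each of the others contributes $2\pi\,dx_l$, with $z_l$ within distance $\eta$ of $x_l$. This gives the proposition.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Theorem \ref{core}]
Translate in $s$ so that $f$ is supported in $1\le s\le2$. We apply the projective transformation that Tao \cite{T} used to compare the Kakeya and Nikodym problems. Put
$$\tilde f(x,t)=t^{-1}f(x/t,1/t)\qquad\text{for }1/2\le t\le1,$$
and $\tilde f=0$ elsewhere. Changing variables, we find
$$\int\tilde f(v+ta,t)\,\frac{dt}t=\int f(a+sv,s)\,ds,\qquad\int\tilde f^n\,\frac{dx\,dt}t=\int f^n .$$
Let $\delta_0=\delta/3$. By hypothesis, for each $x\in[-1,1]^d$ there is an $a\in\RR^d$ so that
$$\int\tilde f(x'+ta',t)\,\frac{dt}t\ge m(x)\qquad\text{whenever }|x'-x|_\infty,\ |a'-a|_\infty\le\delta_0 .$$

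Let $\tau>0$. Since $\tilde f$ is upper semicontinuous, we can choose $g_0\ge\tilde f$ and $g$ as in Lemma \ref{vanish}, with $g$ supported in $\{t>1/4\}$ and $\int g^n/t\le\int f^n+\tau$. Put
$$\epsilon=\frac1{4L},\qquad\eta=\frac{\epsilon^2\delta_0}{2\pi}.$$
If $|q|=\epsilon$ and $t\ge1/3$, then $|q-t|\le(1+3\epsilon)t$. So for large $M$, Lemma \ref{vanish} shows that $U_M$ satisfies the hypothesis of Lemma \ref{thick} at every $x\in[-1,1]^d$, with $\mu=m(x)/(2+6\epsilon)$. Therefore
$$\min_{|W|_\infty\le\eta}|U_M(x+W,0)|\ge\frac{1-\epsilon}{2(1+3\epsilon)}\,m(x).$$
Insert this in Proposition \ref{trace}, and bound the right side by Proposition \ref{count}(3). The constants $c_n$ cancel. Letting $M\to\infty$ and then $\tau\to0$, we obtain
$$\Big(\frac{1-\epsilon}{2(1+3\epsilon)}\Big)^n\int m^n\le\frac{\Lambda^d}2\int f^n .$$
In other words,
$$\|m\|_n\le\frac{1+3\epsilon}{1-\epsilon}\,(2\Lambda)^{1-1/n}\|f\|_n .$$
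Since $\Lambda\le\log(3/\eta)\le L+2\log L+C$ with $C$ absolute, the theorem follows.
\end{proof}

\section{The maximal estimate for round tubes}

In the rest of the paper, all constants $C$ are absolute. We now prove the upper bound in Theorem \ref{main}. We may assume that $f\ge0$. Put $K=10L$. We can afford factors $1+O(1/K)$ in norms, and therefore factors $(1+O(1/K))^n$ in volumes and probabilities.

\subsection{From tubes to segments}

\begin{lemma}\label{segments}
There is a radius $r\in[\delta/K^3,2\delta]$ so that the function $F(x)=(\Avg_{B(x,r)}f^n)^{1/n}$ has the following property. For every $\delta$-tube $T$, there is a parallel segment $\ell$ of length at most $2$ with
$$\Avg_Tf\le e^{2/K}\int_\ell F .$$
\end{lemma}

\begin{proof}
Suppose first that $n\le K^2$, and take $r=\delta/(Kn)$. Let $T^+$ be the concentric tube of radius $\delta+r$ and length $1+2r$. Then
$$\int_Tf\le\int_{T^+}\Avg_{B(x,r)}f\,dx\le\int_{T^+}F .$$
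The ratio of the two cross-sections is $(1+r/\delta)^d\le e^{1/K}$. So one of the segments running the length of $T^+$ will do.

Now suppose that $n>K^2$, and take $r=\delta(1+1/K)$. Let $\ell$ be the axis of $T$, extended by $\delta/K$ at each end. For $x\in\ell$, let $P_x\subset B(x,r)$ be the coaxial cylinder centered at $x$ with radius $\delta$ and length $2\delta/K$. Then $\Avg_Tf\le\int_\ell\Avg_{P_x}f\,dx$. We have $|B(x,r)|\le K(1+1/K)^n|P_x|$, so H\"older's inequality gives
$$\Avg_{P_x}f\le K^{1/n}(1+1/K)F(x)\le e^{2/K}F(x).\qedhere$$
\end{proof}

Define a slightly larger continuous function by
$$F_1(x)^n=\frac1{|B(0,r)|}\int_{B(x,\,r+r/K)}f^n .$$
Then $\|F_1\|_n=(1+1/K)\|f\|_n$, and $F_1(x+h)\ge F(x)$ whenever $|h|\le r/K$.

\subsection{Segments in one cube}

Let $\Omega$ be the set of $\omega\in S^{n-1}$ with $K^{-2}\le\sqrt n\,|\omega_l|\le K^2$ for every $l$. With probability at least $(1-2/K)^n$, all the coordinates of a standard Gaussian vector have absolute value in $[1/K,K]$. In that case its direction lies in $\Omega$. So $\Omega$ fills at least a fraction $(1-2/K)^n$ of the sphere.

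Let $Q$ be a closed axis-parallel cube of side $b=2K^3/\sqrt n$, and let $Q'$ be the concentric open cube of side $(1-2/K)b$. Let $m_Q(\omega)$ be the supremum of $\int_\ell F$ over the closed segments $\ell\subset Q'$ parallel to $\omega$.

\begin{lemma}\label{cube}
We have $\|m_Q\|_{L^n(\Omega)}\le(2+C\log L/L)\,L^{1-1/n}\|F_1\|_{L^n(Q)}$.
\end{lemma}

\begin{proof}
Write the directions in $\Omega$ with $\omega_n>0$ as $\omega=(v,1)/\sqrt{1+|v|^2}$. Then $|v|_\infty\le K^4$ and $d\omega=(1+|v|^2)^{-n/2}dv$. For these $v$ put $m(v)=m_Q(\omega)/\sqrt{1+|v|^2}$, and for other $v$ put $m(v)=0$. This division converts arc length to the measure $dx_n$. Since $m_Q$ is even,
$$\int_\Omega m_Q^n\,d\omega=2\int m^n\,dv .$$

If a point $x\in Q'$ is moved by at most $r/(K\sqrt n)$ in each coordinate, then it stays in $Q$, and the value of $F_1$ at the new point is at least $F(x)$. Rescale $Q$ to $[0,1]^n$, and then contract the first $d$ coordinates by the factor $K^4$. Neither step changes the ratio of $\int m^n$ to $\int_QF_1^n$. The slopes now lie in $[-1,1]^d$, and the permitted displacement is at least $\delta'=\delta/(2K^{11})$.

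So for any $\lambda<1$, Theorem \ref{core} applies to the rescalings of $F_1\chi_Q$ and $\lambda m$, with $\delta'$ in place of $\delta$. We have $\log(1/\delta')\le L+C\log L$ and $2^{1/n}(2L)^{1-1/n}=2L^{1-1/n}$. This gives the lemma.
\end{proof}

\subsection{The end of the proof}

Tile $\RR^n$ by cubes of side $b$. Rotate the tiling together with $\Omega$ uniformly at random, and then translate the tiling uniformly at random.

Fix a direction $\omega$ and a segment $\ell$ parallel to $\omega$ of length at most $2$. With probability at least $(1-2/K)^n$, we have $\omega\in\Omega$. In that case the projection of $\ell$ to each axis of the tiling has length at most $b/K$. So $\ell$ lies in one of the cubes $Q'$ with conditional probability at least $(1-3/K)^n$. By Lemma \ref{segments},
$$\mathbb E\Big[\chi_\Omega(\omega)\sum_Qm_Q(\omega)^n\Big]\ge(1-5/K)^ne^{-2n/K}\,\cK_\delta f(\omega)^n .$$
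Integrate over $\omega$, apply Lemma \ref{cube} to each cube, and take $n$-th roots. We get
$$\|\cK_\delta f\|_n\le(1+C/K)(2+C\log L/L)\,L^{1-1/n}\|F_1\|_n .$$
Since $\|F_1\|_n=(1+1/K)\|f\|_n$, Theorem \ref{main} is proved.

\section{Entropy and capacity estimates}

\subsection{The entropy inequality}

\begin{proof}[Proof of Theorem \ref{entropy}]
We proved sharpness in Subsection \ref{examples}. For the inequality, put $\delta=1/N$, $A'=\delta A$ and $B'=\delta B$. Let $\pi_s(y)$ be the probability that $A'+sB'$ lies in the same cell of the $\delta$-grid as $y$. Consider the random variable
$$S=\int_0^1\log\pi_s(A'+sB')\,ds,\qquad\text{for which}\qquad\mathbb ES=-\int_0^1H(\fl{A+sB})\,ds .$$
For $s\in[0,1]$, define
$$f(y,s)=\Prob\big(|A'+sB'-y|_\infty\le3\delta\big)^{1/n}.$$
This function is upper semicontinuous and compactly supported, and $\int f^n=(6\delta)^d$.

For each cell $c$ with $\Prob(B'\in c)>0$, let $S_c=\mathbb E[S\mid B'\in c]$. Choose a value $(a,v_0)$ of $(A',B')$ with $v_0\in c$ and $S\ge S_c$. Suppose that $v\in c$ and that $\gamma(s)$ stays within $\delta$ of $a+sv$ in $\ell^\infty$. Then the whole cell of $a+sv_0$ lies within $3\delta$ of $\gamma(s)$. By Jensen's inequality,
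$$\int_0^1f(\gamma(s),s)\,ds\ge\int_0^1\pi_s(a+sv_0)^{1/n}\,ds\ge e^{S_c/n}.$$
So we may apply Theorem \ref{core} with $m=e^{S_c/n}$ on each such cell and $m=0$ elsewhere. It gives $\sum_ce^{S_c}\le(CL)^d$. By Jensen's inequality again,
$$H(\fl B)+\mathbb ES=\sum_c\Prob(B'\in c)\log\frac{e^{S_c}}{\Prob(B'\in c)}\le\log\sum_ce^{S_c}\le d\log\log N+Cd.\qedhere$$
\end{proof}

\subsection{The broadcast channel}

We use two standard facts. First, a random integer vector in $\RR^d$ with mean square length $O(d)$ has entropy $O(d)$. Second, if $X$ takes finitely many values in $\RR^d$ and $Z$ is an independent standard Gaussian vector, then the mutual information satisfies
\begin{equation}\label{noise}
|I(X;X+Z)-H(\fl X)|\le Cd .
\end{equation}
Indeed, $I(X;X+Z\mid\fl X)\le Cd$ by the Gaussian capacity bound, and $H(\fl X\mid X+Z)\le H(\fl{X+Z}-\fl X)\le Cd$ by the first fact.

\begin{proof}[Proof of Theorem \ref{channel}]
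We begin with the upper bound. Let $W_1,W_2$ be the messages, and put $X^s=sX_1+X_2$. By Fano's inequality and \eqref{noise}, uniformly in $s$,
\begin{align*}
dR_1&\le I(X_1;Y_1\mid W_2)+o(d)\le H(\fl{X_1}\mid W_2)+Cd,\\
dR_2&\le I(X^s;Y_2)-I(X^s;Y_2\mid W_2)+o(d)\le\tfrac d2\log P-H(\fl{X^s}\mid W_2)+Cd .
\end{align*}
Let $N=\lceil\sqrt P\rceil$ and $G=\fl{X_1/N}$. The power constraint gives $H(G)\le Cd$. Condition on $(W_2,G)$, and apply Theorem \ref{entropy} with $A=X_2$ and $B=X_1-NG$. Under this conditioning $X^s$ differs from $A+sB$ by a constant vector, which changes the entropy of the integer part by at most $d\log2$. Therefore
$$H(\fl{X_1}\mid W_2)\le\int_0^1H(\fl{X^s}\mid W_2)\,ds+d\log\log N+Cd .$$
Adding the two rate bounds and averaging over $s$ gives $R_1+R_2\le\frac12\log P+\log\log P+C$.

For the lower bound, we use the Perron tree as a code. Let $N$ be the largest power of $2$ with $N\le\sqrt P$. Let $A$ and $B$ be as in Subsection \ref{examples}, and note that $A$ is a function of $B$. Choose both codebooks at random, with independent letters uniform in $\{0,\dots,N-1\}$. When the current letters of the two codewords are $B$ and $\Theta$, send $X_1=B$ and the number $X_2\in[0,N)$ congruent to $A+\Theta$ modulo $N$.

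By \eqref{noise}, the first receiver can decode at rate $\log N-C$. The second receiver computes
$$\fl{Y_2}\equiv\Theta+\fl{A+sB+Z_2}\pmod N .$$
Averaged over the first codebook, this is a memoryless additive noise channel. By \eqref{perron}, its mutual information is at least $\log\log N-C$ for every $s$. At any smaller rate, the usual random coding bound with Chebyshev's inequality gives expected error $O_N(1/d)$, uniformly in $s$.

So there is one pair of codebooks with error $o(1)$ for the first receiver, and for the second receiver at all points of a $d^{-3/4}$-net in $[0,1]$. Changing $s$ by $d^{-3/4}$ moves the mean of $Y_2$ by at most $Nd^{-1/4}$, and so it changes the law of $Y_2$ by $o(1)$ in total variation. Hence the same code works for every $s$, and $\mathcal C(P)\ge\frac12\log P+\log\log P-C$.
\end{proof}

\end{document}
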